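\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{font=\normalfont,itemsep=3pt}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}

\title[The matrix Fej\'er--Riesz theorem on normal varieties]
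{The Matrix Fej\'er--Riesz Theorem on Normal Real Varieties: A Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all normal affine real varieties, compact or not, on which every positive semidefinite matrix polynomial is a sum of hermitian squares. In particular, we settle the question for all nonsingular varieties. The unresolved case was that of surfaces. A normal surface has this property exactly when it maps birationally, without contracting a nonreal curve, to a normal affine surface with compact real locus whose singularities are rational and are resolved by real projective lines.

\smallskip

We also solve the local scalar problem for normal surface singularities in every embedding dimension. Every nonnegative germ is a sum of squares if and only if the singularity is of the type just described, and then two squares suffice. This yields a classification of the compact normal surfaces on which every nonnegative polynomial is a sum of squares.

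\smallskip

The proofs relate positivity to self-dual vector bundles and to the cohomology of a resolution. As an application, we characterize the validity of the matrix Fej\'er--Riesz theorem with gaps on planar semialgebraic sets described by their boundary curves.
\end{abstract}

\keywords{Fej\'er--Riesz factorization, matrix polynomials, sums of squares, real algebraic surfaces, rational singularities, saturated preorderings}
\subjclass[2020]{Primary 14P05, 13J30; Secondary 14J17, 11E25, 47A68}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background and motivation}
A matrix polynomial that is positive semidefinite on the line or on the circle factors as $G^*G$. This is the matrix Fej\'er--Riesz theorem. Zalar \cite{Zalar} extended it to compact semialgebraic subsets of the line. Jindal and Zalar \cite{JZ} then showed that, on such sets, certificates for all nonnegative scalar polynomials imply certificates with operator coefficients, with a fixed additive increase in degree. These results belong to a general problem going back to Hilbert: on which real varieties and semialgebraic sets does positivity always have a certificate without denominators?

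\medskip

Scheiderer answered the scalar question for irreducible curves and showed that the answer is always negative in dimension at least three \cite{Sch00,Sch03}. In dimension two, he obtained a positive answer for nonsingular surfaces with compact real locus \cite{Sch06}. Dritschel, Klep, McCullough and Vol\v ci\v c \cite{DKMV} recently proved the matrix version of that theorem. They also point out that operator coefficients are impossible already on the torus, because degree bounds fail there \cite{Sch05}. Matrices are therefore the natural coefficients for surfaces.

\medskip

Much less has been known about surfaces that are noncompact or singular. For noncompact sets there is a negative result when all divisors at infinity are real \cite{Sch00}, and there are positive scalar examples, such as Marshall's theorem on the strip \cite{Marshall}. For singularities, Ruiz \cite{Ruiz} and Fernando \cite{Fe02} listed the surface germs in $\R^3$ on which nonnegative germs are sums of squares; see \cite{Fe22} for more general residue fields. In higher embedding dimension, families of examples were known \cite{Fe03}, but to our knowledge no criterion. In this paper we solve the global matrix problem and the local scalar problem for surfaces under the single hypothesis of normality.

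\subsection{Notation}
A \emph{real variety} is an integral separated scheme $X$ of finite type over $\R$ in which $X(\R)$ is Zariski dense. We write $X_\C$ for its complexification and, if $X$ is affine, $\R[X]$ for its coordinate ring. A closed point is \emph{real} or \emph{nonreal} according as its residue field is $\R$ or $\C$. The words \emph{normal} and \emph{singular} refer to points of both kinds. For affine $X$, put
\[
B(X)=\{f\in\R[X]\ \colon\ f\text{ is bounded on }X(\R)\}.
\]

For an $\R$-algebra $A$, let $A[i]=A\otimes_\R\C$, and let $G^*$ be the conjugate transpose of a matrix $G$ over $A[i]$. An affine real variety $X$ has the \emph{Fej\'er--Riesz property} if, for every $n$ and every hermitian $F\in\R[X][i]^{n\times n}$,
\[
F\succeq0\text{ on }X(\R)
\quad\Longrightarrow\quad
F=G^*G\ \text{ for some $m$ and some }G\in\R[X][i]^{m\times n}.
\]
Separating real and imaginary parts shows that real symmetric matrices lead to the same notion. For a local $\R$-algebra $A$, an element of $A$ or a hermitian matrix over $A[i]$ is \emph{psd} if it becomes positive semidefinite under every homomorphism from $A$ to a real closed field.

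\medskip

We identify a prime divisor on a normal scheme with its valuation $v$, and denote the valuation ring by $\OO_v$. The divisor is \emph{real} if the residue field of $\OO_v$ can be ordered, and \emph{nonreal} otherwise. Thus an irreducible curve on a real surface is real exactly when it has infinitely many real points. For real $v$ we have
\begin{equation}\label{eq:real-valuation}
v(a_1^2+\dots+a_m^2)=2\min_j v(a_j).
\end{equation}

A point of a normal surface over $\R$, or its local ring $A$, is \emph{split rational} if the residue field is $\R$ and there is a resolution $W\to\Spec A$ such that
\[
H^1(W,\OO_W)=0
\qquad\text{and}\qquad
\text{every exceptional curve is isomorphic to }\PP^1_\R .
\]
The first condition is the usual definition of a rational singularity. Both conditions can be tested on the minimal resolution and are unaffected by completion. Examples are nonsingular real points and all toric surface singularities, such as $xy=z^k$ and the cones over rational normal curves.

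\subsection{Main results}
Open subsets of the affine line have the Fej\'er--Riesz property, by the classical theorem. Our first result identifies all other normal varieties that have it.

\begin{introthm}\label{thmA}
Let $X$ be a normal affine real variety of positive dimension that is not isomorphic to an open subset of the affine line. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X$ has the Fej\'er--Riesz property.
\item $\dim X\le2$, and there is a birational morphism $X\to X_0$ to a normal affine real variety such that
\begin{enumerate}[label=(\alph*)]
\item $X_0(\R)$ is compact;
\item every singular point of $X_0$ is split rational, and in particular real;
\item no nonreal curve of $X$ is contracted to a point.
\end{enumerate}
\end{enumerate}
If these conditions hold and $\dim X=2$, then one can take $X_0=\Spec B(X)$.
\end{introthm}

\begin{remark}
We add four comments on Theorem~\ref{thmA}.
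\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The new content is in dimension two. The case in which $X=X_0$ is a nonsingular surface is the theorem of \cite{DKMV}.
\item A normal affine surface with compact real locus has the Fej\'er--Riesz property if and only if all its singular points are split rational.
\item Singularities enter even if one is interested only in nonsingular $X$. For instance, let $X$ arise from a compact normal surface $X_0$ by deleting a principal real curve through all singular points. Then $X$ is nonsingular and $B(X)=\R[X_0]$, so the answer for $X$ depends on the deleted singularities.
\item We do not treat nonnormal varieties. Nor do we classify the noncompact surfaces with the weaker scalar property.
\end{enumerate}
\end{remark}

Condition (b) comes from our second result. It is new already for scalars, and for normal singularities it extends the classification of Ruiz and Fernando to arbitrary embedding dimension.

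\begin{introthm}\label{thmB}
Let $A$ be a complete normal noetherian local $\R$-algebra of dimension two with residue field $\R$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item Every psd element of $A$ is a sum of squares.
\item Every psd element of $A$ is a sum of two squares.
\item For every $n$, every psd hermitian $F\in A[i]^{n\times n}$ equals $G^*G$ with $G\in A[i]^{n\times n}$.
\item $A$ is split rational.
\end{enumerate}
\end{introthm}

The third result gives the exact range of Scheiderer's theorem on compact surfaces in the normal case.

\begin{introthm}\label{thmC}
Let $X$ be a normal affine real surface with $X(\R)$ compact. Every $f\in\R[X]$ that is nonnegative on $X(\R)$ is a sum of squares if and only if every real singular point of $X$ is split rational and the local ring at every nonreal singular point is factorial.
\end{introthm}

Thus the passage from scalars to matrices, which always succeeds on compact subsets of the line \cite{Zalar,JZ}, succeeds on a compact normal surface with the scalar property exactly when there is no nonreal singular point.

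\subsection{Further consequences}
For $S=\{g_1,\dots,g_s\}\subseteq\R[x,y]$, put
\[
K_S=\{g_1\ge0,\dots,g_s\ge0\}\subseteq\R^2,
\qquad
X_S=\Spec\R[x,y,z_1,\dots,z_s]/(z_1^2-g_1,\dots,z_s^2-g_s).
\]
We call $S$ a \emph{boundary description} if $s\ge1$, the $g_j$ are nonconstant, their product is squarefree, and each irreducible factor of the product has infinitely many zeros in $K_S$. For such descriptions we can decide whether the matrix Fej\'er--Riesz theorem with gaps holds. Sufficient conditions in the scalar case were given in \cite{Sch06,CKM}.

\begin{corollary}\label{cor:gaps}
Let $S$ be a boundary description. Then $X_S$ is a normal affine real surface, and the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item Every hermitian matrix polynomial $F$ with $F\succeq0$ on $K_S$ has the form
\[
F=\sum_{\alpha\in\{0,1\}^s}g_1^{\alpha_1}\cdots g_s^{\alpha_s}\,G_\alpha^*G_\alpha
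\]
with rectangular matrices $G_\alpha$ over $\C[x,y]$.
\item $X_S$ satisfies condition \textup{(ii)} of Theorem~\ref{thmA}.
\end{enumerate}
If $K_S$ is compact, these hold if and only if every singular point of $X_S$ is split rational.
\end{corollary}

For example, certificates always exist for $S=\{1-x^2-y^2,\,y^2-x^3\}$ and for the unbounded set given by $S=\{x,\,1-x,\,y,\,1-xy\}$. They do not always exist on the strip $S=\{x(1-x)\}$, so Marshall's theorem does not extend to matrices. See Subsection~\ref{ssec:examples}.

\begin{corollary}\label{cor:analytic}
Let $\OO=\R\{x_1,\dots,x_n\}/I$ be a normal analytic algebra of dimension two. Every element of $\OO$ that is nonnegative on the real zero set germ of $I$ is a sum of squares if and only if the completion of $\OO$ is split rational. In that case two squares suffice.
\end{corollary}

\subsection{Proof overview and organization}
For sufficiency in Theorem~\ref{thmA} we follow the strategy of \cite{DKMV}: a rational factorization of $F$ is enclosed in a self-dual lattice, to which a strict Positivstellensatz is applied. Our addition is that such a lattice is trivial on every real projective line. It therefore descends through split rational singularities.

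\medskip

Most of the work lies in necessity. The Fej\'er--Riesz property forces every self-dual lattice on a suitable partial compactification to be a direct summand of a trivial bundle. We test this on lattices of rank two, which are geometric versions of Kneser's neighbours \cite{Kneser}. A Chern class computation then shows that the bounded polynomials define a birational morphism. The description of $B(X)$ by a compactification is in the spirit of Plaumann and Scheiderer \cite{PS}.

\medskip

For Theorem~\ref{thmB} we perturb a positive section of $L^2$ by an arbitrary one, a device familiar from Hilbert's counterexamples. This turns condition (i) into the identity $H^0(L^2)=H^0(L)^2$ for certain line bundles $L$. The identity lets us first contract all nonreal exceptional curves and then lower the degree of $L$ to zero while keeping $H^1(L)=0$. The outcome is a real counterpart of the theorems of Lipman \cite{Lipman} and Cutkosky \cite{Cutkosky}, which characterize rational singularities by products of integrally closed ideals.

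\medskip

Section~\ref{sec:tools} contains preliminaries and Section~\ref{sec:lattices} treats lattices. Theorems~\ref{thmB}, \ref{thmA} and~\ref{thmC} are proved, in this order, in Sections~\ref{sec:B}--\ref{sec:C}. The corollaries are derived in Section~\ref{sec:further}.

\section{Preliminaries}\label{sec:tools}
We use resolution of singularities and intersection theory on surfaces freely, and refer to \cite{BCR} for basic real algebra. We also need the following known results.

\begin{theorem}\label{thm:known}
Let $X$ be an affine real variety with $X(\R)$ compact.
\begin{enumerate}[label=(\roman*)]
\item A hermitian matrix over $\R[X][i]$ that is positive definite on $X(\R)$ equals $G^*G$ for a rectangular matrix $G$ over $\R[X][i]$ \textup{\cite{Schmudgen,SH}}.
\item An element of $\R[X]$ that is a sum of squares in the localization at every maximal ideal is a sum of squares in $\R[X]$ \textup{\cite{Sch06}}.
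\end{enumerate}
Let $(A,\mm)$ be a noetherian local $\R$-algebra.
\begin{enumerate}[label=(\roman*),start=3]
\item An element of $A$ that is strictly positive under every homomorphism to a real closed field is a sum of squares \textup{\cite{Sch01}}.
\item If $A$ is complete of dimension two with residue field $\R$, then an element that is a sum of squares modulo every power of $\mm$ is a sum of squares.
\end{enumerate}
\end{theorem}

Part (iv) combines two facts. The number of squares needed in $A$ is bounded \cite{FRS}, and a polynomial equation over $A$ that is solvable modulo every power of $\mm$ is solvable \cite{PP}.

\begin{lemma}\label{lem:transfer}
Let $X$ be an affine real surface with $X(\R)$ compact, on which every nonnegative polynomial is a sum of squares. Then, for each $p\in X(\R)$, every psd element of $A=\widehat\OO_{X,p}$ is a sum of squares.
\end{lemma}

\begin{proof}
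Choose generators $x_1,\dots,x_n$ of $\R[X]$ vanishing at $p$, and put $\rho=\sum x_j^2$. Let $f\in A$ be psd, let $k\ge1$, and choose $f_0\in\R[X]$ with $f_0\equiv f$ modulo $\mm^{2k+1}$.

We claim that $f_0+\rho^k\ge0$ near $p$. Otherwise, curve selection gives a local homomorphism $A\to\R[[t]]$, nonzero on $\mm$, under which $f_0+\rho^k$ has a negative initial coefficient. But the image of $f$ is nonnegative for the ordering with $t>0$, and the image of $\rho^k$ is positive and has smaller order than that of $f_0-f$. This proves the claim.

By compactness, $f_0+\lambda\rho^k\ge0$ on $X(\R)$ for large $\lambda$. Hence $f$ is a sum of squares modulo $\mm^{2k}$, and Theorem~\ref{thm:known}(iv) applies.
\end{proof}

The next lemma is a standard type of consequence of Artin's theory \cite{Artin66}.

\begin{lemma}\label{lem:trivial}
Let $W$ be a resolution of the spectrum of the local ring, or complete local ring, of a rational surface singularity over $\C$. A vector bundle $\mathcal E$ on $W$ that is trivial on every exceptional curve is trivial.
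\end{lemma}

\begin{proof}
We may assume that there are exceptional curves. They are projective lines, and every exceptional cycle $Z>0$ satisfies $\chi(\OO_Z)\ge1$, so $(Z+K_W)\cdot Z<0$. Some component $\Gamma$ of $Z$ therefore has $(Z+K_W)\cdot\Gamma<0$, which by adjunction means $(Z-\Gamma)\cdot\Gamma\le1$. By induction, the sequences
\[
0\longrightarrow\OO_\Gamma(-(Z-\Gamma))\longrightarrow\OO_Z\longrightarrow\OO_{Z-\Gamma}\longrightarrow0
\]
give a filtration of $\OO_Z$ with quotients $\OO_\Gamma(d)$, $d\ge-1$. The last quotient is $\OO_{\Gamma_0}$ for some exceptional curve $\Gamma_0$.

Let $Z_0$ be the fundamental cycle. Then $-Z_0$ is nef and $\chi(\OO_{Z_0})=1$ \cite{Artin66}. The filtrations give $H^1(\mathcal E(-Z_0)|_Z)=0$ for all $Z$, so $H^1(W,\mathcal E(-Z_0))=0$ by the theorem on formal functions. Since $\chi(\OO_{Z_0})=1$, all quotients but the last in the filtration of $\OO_{Z_0}$ have $d=-1$. Hence the restriction
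\[
H^0(W,\mathcal E)\longrightarrow H^0(\mathcal E|_{Z_0})\cong H^0(\mathcal E|_{\Gamma_0})
\]
is surjective. Lift a basis. The determinant of the lifted sections is nonzero on $\Gamma_0$, and on each exceptional curve it vanishes either identically or nowhere. As the exceptional fibre is connected, the determinant has no zero on it, and so has no zero on $W$.
\end{proof}

We will recognize blow-ups by the following form of the uniqueness of Rees valuations.

\begin{lemma}\label{lem:rees}
Let $A$ be a normal noetherian domain, let $J\ne0$ be an ideal, and let $v_1,\dots,v_r$ be discrete valuations of the fraction field that are nonnegative on $A$. Suppose that
\begin{equation}\label{eq:rees}
J^m=\{f\in A\ \colon\ v_j(f)\ge m\,v_j(J),\ 1\le j\le r\}
\end{equation}
for infinitely many $m$. Then the blow-up of $J$ is normal, and each of its prime divisors along which $J$ vanishes is one of the $v_j$.
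\end{lemma}

\begin{proof}
For $0\ne a\in J$ we claim that
\[
A[J/a]=A[1/a]\ \cap\bigcap_{j\,\colon\,v_j(a)=v_j(J)}\OO_{v_j}.
\]
The inclusion from left to right is clear. If $g$ lies in the right side, then for all large $m$ the element $a^mg$ lies in the right side of \eqref{eq:rees}. Thus $g\in J^m/a^m$ for some $m$, proving the claim. In particular, the chart $A[J/a]$ is normal. Its localization at any prime of height one occurs in every family of discrete valuation rings defining it \cite[Theorem~12.3]{Matsumura}. If the prime contains $a$, this localization must be one of the $\OO_{v_j}$.
\end{proof}

\section{Self-dual lattices}\label{sec:lattices}

\subsection{Basic properties}
Let $W$ be a normal real variety of dimension at most two, or a resolution of a split rational local ring, and let $K$ be its function field. Since $K$ can be ordered, $\xi^*\xi\ne0$ for every nonzero $\xi\in K(i)^r$. For a prime divisor $v$ of $W$, the ring $R_v=\OO_v[i]$ is a principal ideal domain. For an $R_v$-submodule $L\subseteq K(i)^r$, put
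\[
L^\vee=\{\xi\in K(i)^r\ \colon\ \eta^*\xi\in R_v\text{ for all }\eta\in L\}.
\]
A \emph{self-dual lattice} $\Lambda$ on $W$ is a family of finitely generated modules $\Lambda_v=\Lambda_v^\vee$ such that $\Lambda_v$ is \emph{standard}, that is, equal to $R_v^r$, for all but finitely many $v$. We identify $\Lambda$ with the reflexive coherent sheaf on $W_\C$ having these stalks in codimension one \cite[Chapter~VII, \S4]{Bourbaki}.

If $v$ splits into two divisors $Z\ne\overline Z$ on $W_\C$, the stalk at $Z$ may be prescribed freely. If the columns of $T$ form a basis at $Z$, self-duality says that the columns of $(T^*)^{-1}$ form a basis at $\overline Z$.

\begin{lemma}\label{lem:extend}
Every finitely generated $R_v$-module $L\subseteq K(i)^r$ with $L\subseteq L^\vee$ is contained in a self-dual one. If $v$ is nonreal, then for some $r$ there is a nonstandard self-dual $R_v$-module.
\end{lemma}

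\begin{proof}
The module $M=L+R_v^r$ is free of rank $r$, so $M^{\vee\vee}=M$. Put $\Lambda_v=L+M^\vee$. By the modular law,
\[
\Lambda_v^\vee=L^\vee\cap(L+R_v^r)=L+(L^\vee\cap R_v^r)=\Lambda_v.
\]
Now let $v$ be nonreal, with uniformizer $\pi$. Since $-1$ is a sum of squares modulo $\pi$, it is one modulo $\pi^2$. So there is $a\in\OO_v^r$ with $a_1=1$ and $a^*a\in\pi^2\OO_v$. Apply the first part to $L=R_v\,a/\pi$.
\end{proof}

\begin{lemma}\label{lem:lines}
If $W$ is regular, then a self-dual lattice $\Lambda$ is a vector bundle on $W_\C$, and its hermitian form is positive definite at every real point. Moreover, $\Lambda$ is trivial on $\Gamma_\C$ for every curve $\Gamma\subseteq W$ isomorphic to $\PP^1_\R$.
\end{lemma}

\begin{proof}
Reflexive sheaves on regular schemes of dimension at most two are locally free. The pairing is perfect in codimension one, hence everywhere. If $\xi$ is a local section at a real point $y$, then $\xi^*\xi$ is regular at $y$ and is a sum of squares in $K$. It is therefore nonnegative at the regular point $y$. Being nondegenerate, the form is positive definite there.

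Write $\Lambda|_{\Gamma_\C}=\bigoplus\OO(a_j)$. Self-duality gives $\sum a_j=0$. If some $a_j>0$, there is a section $\xi\ne0$ on $\Gamma_\C$ vanishing at a real point. The regular function $\xi^*\xi$ on $\Gamma$ is constant, hence zero. Then $\xi$ vanishes on all of $\Gamma(\R)$, a contradiction.
\end{proof}

\subsection{Construction of certificates}

\begin{proposition}\label{prop:sufficient}
In Theorem~\ref{thmA}, condition \textup{(ii)} implies condition \textup{(i)}.
\end{proposition}

\begin{proof}
Let $F$ be hermitian and positive semidefinite on $X(\R)$. Diagonalization and Artin's solution of Hilbert's 17th problem give $F=C^*C$ with $C\in K(i)^{r\times n}$. Let $W\to X_0$ be the minimal resolution. By (c), every nonreal prime divisor $v$ of $X$ is a prime divisor of $X_0$, hence of $W$. At each such $v$ where $C$ has a pole, Lemma~\ref{lem:extend} provides a self-dual $\Lambda_v$ containing the columns of $C$. Take $\Lambda_v$ standard at all other prime divisors of $W$.

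By (b) and Lemmas~\ref{lem:lines} and~\ref{lem:trivial}, the bundle $\Lambda$ is the pull-back of the projective $\R[X_0][i]$-module $P=H^0(W_\C,\Lambda)$. Every real point of $X_0$ lifts to a real point of $W$, so the form on $P$ is positive definite on $X_0(\R)$. Write $P$ as the image of an idempotent matrix $e$, and extend the form to the ambient free module by
\[
\xi\longmapsto\langle e\xi,e\xi\rangle_P+((1-e)\xi)^*((1-e)\xi).
\]
This form is positive definite on $X_0(\R)$. By (a) and Theorem~\ref{thm:known}(i), we obtain an isometric map $\iota\colon P\to\R[X_0][i]^m$. Extend it linearly to $K(i)^r$ and put $G=\iota C$.

Then $G^*G=F$. By construction, $G$ has no pole along a nonreal prime divisor of $X$. By \eqref{eq:real-valuation}, applied to the diagonal entries of $F$, it has none along a real one. Since $X$ is normal, $G$ has entries in $\R[X][i]$.
\end{proof}

\subsection{Test lattices}

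\begin{lemma}\label{lem:test}
Let $V$ be a nonsingular projective real surface, and let $\mathcal Z$ be a finite set of smooth irreducible curves on $V_\C$ that is stable under conjugation.
\begin{enumerate}[label=(\roman*)]
\item There is a self-dual lattice $\Lambda$ of rank two on $V$, trivial on every $Z\in\mathcal Z$, with $c_1(\Lambda)=0$ and $c_2(\Lambda)>0$.
\item If $Z\in\mathcal Z$ and $Z\cap\overline Z=\varnothing$, there is a self-dual lattice $\Lambda$ on $V$ such that $\Lambda|_Z$ is not globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a very ample divisor on $V$, and let $C=\{a+ib=0\}$ for general real sections $a,b$ of $\OO(H)$. Then $C$ is smooth, irreducible, different from $\overline C$, and transversal to the curves in $\mathcal Z$. Also, $C\cap\overline C$ avoids these curves. For a nonconstant rational function $\varphi$ on $C$, define $\Lambda$ to have the stalk
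\[
\{(\xi_1,\xi_2)\in\OO_{V_\C,C}^2\ \colon\ \xi_1|_C=\varphi\,\xi_2|_C\}
\]
at $C$, the dual stalk at $\overline C$, and standard stalks elsewhere. Then $\det\Lambda=\OO(\overline C-C)\cong\OO$.

\smallskip

Let $Z\in\mathcal Z$ and $x\in C\cap Z$, and suppose that $\varphi(x)=0$. By transversality, $\varphi$ lifts near $x$ to a regular function $\psi$ vanishing on $Z$. If $c$ is a local equation of $C$, then the columns of
\[
T=\begin{pmatrix}c&\psi\\0&1\end{pmatrix},
\qquad
(T^*)^{-1}=\begin{pmatrix}1/c^*&0\\-\psi^*/c^*&1\end{pmatrix}
\]
are bases of $\Lambda$ near $x$ and near $\overline x$, respectively. These matrices become diagonal on $Z$ and on $\overline Z$, respectively. If $\varphi(x)=\infty$, the same holds with the two coordinates exchanged.

For (ii), choose $\varphi$ with zeros at all points of $C\cap Z$ and poles at all points of $C\cap\overline Z$. Then $\Lambda|_Z=\OO_Z(-C)\oplus\OO_Z(\overline C)$, and the first summand has negative degree.

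\smallskip

For (i), choose $\varphi$ vanishing on $C\cap Z$ for all $Z\in\mathcal Z$, with degree $d>H^2/2$. Then $\Lambda|_Z=\OO_Z(\overline C-C)\oplus\OO_Z$ is trivial. Let $\Lambda'$ be the kernel of the surjection $\OO^2\to\varphi^*\OO_{\PP^1}(1)$ given by $\xi_1-\varphi\xi_2$. It is a vector bundle with
\[
\chi(\Lambda')=2\chi(\OO)-d-\chi(\OO_C),
\qquad
\Lambda'\subseteq\Lambda\subseteq\Lambda'(\overline C).
\]
The quotient $\Lambda/\Lambda'$ embeds in $\Lambda'(\overline C)|_{\overline C}\subseteq\OO_{\overline C}(\overline C)^2$. It lies in the line subbundle spanned generically by $(1,-\varphi^*)$, where $\varphi^*$ is the conjugate function on $\overline C$. This subbundle has degree $H^2-d$. Therefore
\[
\chi(\Lambda)\le\chi(\Lambda')+H^2-d+\chi(\OO_C)=2\chi(\OO)+H^2-2d.
\]
By Riemann--Roch, $c_2(\Lambda)=2\chi(\OO)-\chi(\Lambda)\ge2d-H^2>0$.
\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{sec:B}
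Let $(A,\mm)$ be as in Theorem~\ref{thmB}, with fraction field $K$. The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate.

\subsection{Factorization on split rational singularities}

\begin{proof}[Proof of \textup{(iv)}$\Rightarrow$\textup{(iii)}]
Let $W$ be a resolution whose exceptional curves are real projective lines. We first show that an element $f\in K$ that is positive in every ordering of $K$ has the form $g^*g$ with $g\in K(i)$.

The order of $f$ along a real prime divisor is even, by the Baer--Krull theorem. A nonreal prime divisor of $W$ is not exceptional. Its residue field is thus isomorphic to $\C((t))$, and it splits on $W_\C$. Consequently $\dv f=D+\overline D$ for a divisor $D$ on $W_\C$. Each exceptional curve $\Gamma$ is conjugation invariant, so
\[
2\,D\cdot\Gamma=(D+\overline D)\cdot\Gamma=0.
\]
By Lemma~\ref{lem:trivial}, $D=\dv g$ for some $g$. Then $f/(g^*g)$ is a unit of $A$ that is positive in the orderings of $K$. It is therefore a square, and can be absorbed in $g$.

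Now let $F\in A[i]^{n\times n}$ be psd. Diagonalization over $K(i)$ gives $F=C^*C$ with $C\in K(i)^{n\times n}$. By Lemma~\ref{lem:extend}, the columns of $C$ are global sections of a self-dual lattice on $W$. By Lemmas~\ref{lem:lines} and~\ref{lem:trivial}, this lattice has a global basis, given by the columns of a matrix $T$. So $C=TC'$ with $C'\in A[i]^{n\times n}$. The matrix $T^*T$ has entries in $A[i]$ and is positive definite modulo $\mm$. As $A$ is complete, Cholesky factorization gives $T^*T=U^*U$ with $U\in A[i]^{n\times n}$. Take $G=UC'$.
\end{proof}

\subsection{Multiplication of sections}
For the rest of this section, assume (i). A \emph{model} is a normal integral scheme $W$ with a projective birational morphism to $\Spec A$. This morphism is an isomorphism away from the closed fibre. All closed points of $W$ lie in that fibre, and the real ones form a compact space $W(\R)$.

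For a line bundle $L$ on $W$, a section of $L^2$ is \emph{positive} at $y\in W(\R)$ if it equals $ug^2$, where $g$ generates $L$ at $y$ and $u(y)>0$. We call $L$ \emph{admissible} if $L=\OO_W(-E)$ for a nonzero effective Cartier divisor $E$ all of whose components, exceptional or not, are real. In this case $H^0(L)$ and $H^0(L^2)$ are ideals of $A$ contained in $\mm$.

\begin{lemma}\label{lem:multiplication}
Every model $W$ has a real point. If $L$ is admissible and some section of $L^2$ is positive on $W(\R)$, then
\[
H^0(L^2)=H^0(L)^2 .
\]
\end{lemma}

\begin{proof}
Let $\alpha\colon A\to\mathbf R$ be a homomorphism to a real closed field with $\ker\alpha\ne\mm$. Let $\mathbf V$ be the convex hull of $\R$ in $\mathbf R$, a valuation ring with residue field $\R$. Since $\varepsilon\pm a$ is a square for all $a\in\mm$ and all real $\varepsilon>0$, the map $\alpha$ is a local homomorphism into $\mathbf V$. By the valuative criterion of properness, it extends to a local homomorphism $\OO_{W,y}\to\mathbf V$ for some $y\in W(\R)$.

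If $W(\R)$ were empty, no such $\alpha$ would exist, and every element of $\mm$ would be psd. This contradicts (i), since a sum of squares in $\mm$ lies in $\mm^2$.

The same observation shows that a section $f$ of $L^2$ that is positive on $W(\R)$ is psd. By (i), $f=\sum a_j^2$ with $a_j\in A$, and \eqref{eq:real-valuation} gives $a_j\in H^0(L)$. So $f\in H^0(L)^2$. For arbitrary $h\in H^0(L^2)$, compactness makes $h+\lambda f$ positive on $W(\R)$ for large $\lambda$. Hence $h\in H^0(L)^2$ too.
\end{proof}

\subsection{Contraction of the nonreal curves}

\begin{lemma}\label{lem:contract}
There is a model $W$ with one-dimensional closed fibre on which every exceptional curve is real and is a Cartier divisor, and which carries an ample admissible line bundle.
\end{lemma}

\begin{proof}
Choose a resolution $\widetilde W$ whose closed fibre is a curve with regular irreducible components. The nonreal components then have no real points. By Lemma~\ref{lem:multiplication}, there are real components $\Gamma_1,\dots,\Gamma_r$, with $r\ge1$.

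Let $\widetilde E$ be an effective divisor, supported on the whole closed fibre, with $\OO(-\widetilde E)$ very ample. Let $E=\sum e_j\Gamma_j$ be its part on the real components, and put
\[
J_m=H^0(\widetilde W,\OO(-mE))=\{f\in A\ \colon\ v_{\Gamma_j}(f)\ge me_j,\ 1\le j\le r\}.
\]
The subsheaf $\OO(-m\widetilde E)\subseteq\OO(-mE)$ is globally generated, and the two sheaves agree off the nonreal components. So $v_{\Gamma_j}(J_1)=e_j$, and a sum of squares of generators of $J_m$ is a section of $\OO(-2mE)$ that is positive on $\widetilde W(\R)$. Lemma~\ref{lem:multiplication} gives $J_{2m}=J_m^2$. Thus $J_1^m=J_m$ whenever $m$ is a power of two.

By Lemma~\ref{lem:rees}, the blow-up $W$ of $J_1$ is a model whose exceptional curves are among the $\Gamma_j$. Every $\Gamma_j$ occurs, because the sections of $\OO(-\widetilde E)$ define a nonconstant map on it. On $W$ the sheaf $J_1\OO_W=\OO_W(-E)$ is invertible, ample and admissible.

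The model $W$ does not depend on $\widetilde E$. Indeed, if two models have the same prime divisors, then neither projection from the normalized graph contracts a curve, and both are isomorphisms by Zariski's main theorem. For large $k$, we may apply the construction to $k\widetilde E+\Gamma_j$. Hence $kE+\Gamma_j$ is Cartier on $W$, and so is $\Gamma_j$.
\end{proof}

\subsection{Vanishing of cohomology}
Call a line bundle $L$ on a model \emph{good} if it is admissible, $H^1(L)=0$, and $L$ has a section that does not vanish identically on any exceptional curve.

\begin{lemma}\label{lem:generated}
A good line bundle on a model with one-dimensional closed fibre is globally generated.
\end{lemma}

\begin{proof}
Let $s$ be a section as in the definition, with zero scheme $D$. Then $D$ is proper and quasi-finite over $A$, so it is affine and has finitely many closed points. The sequence
\[
0\longrightarrow L\xrightarrow{\ s\ }L^2\longrightarrow L^2|_D\longrightarrow0
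\]
shows that $H^0(L^2)\to H^0(L^2|_D)$ is onto. Choose $h\in H^0(L^2)$ that is nonzero at all closed points of $D$ and positive at the real ones. For large $\lambda$, the section $h+\lambda s^2$ is positive at every real point of the model. By Lemma~\ref{lem:multiplication}, $h\in H^0(L)^2$. So $L$ is generated along $D$, and elsewhere it is generated by $s$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $W$ be as in Lemma~\ref{lem:contract}, and let $L$ be good on $W$. If the total degree $\sum_\Gamma\deg L|_\Gamma$ over the exceptional curves is positive, then there is a good line bundle on $W$ of smaller total degree.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:generated}, $L$ defines a morphism $\phi$ to projective space. It is nonconstant on some exceptional curve $\Gamma$. As $\Gamma(\R)$ is infinite, we can choose $y\in\Gamma(\R)$ such that $W$ and the reduced closed fibre are regular at $y$, the map $\phi|_\Gamma$ is unramified at $y$, and no exceptional curve is contracted to $\phi(y)$. A general real hyperplane through $\phi(y)$ gives a section $s$ that vanishes on no exceptional curve and such that $s|_\Gamma$ has a simple zero at $y$.

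The zero scheme of $s$ is finite over the complete ring $A$, so it is a disjoint union of local schemes. Its component $\Delta$ through $y$ is regular with residue field $\R$. Thus $\Delta\cong\Spec\R[[t]]$ is a real prime Cartier divisor. We claim that
\begin{equation}\label{eq:onto}
H^0(W,L)\longrightarrow H^0(L|_\Delta)\cong\R[[t]]
\quad\text{is surjective.}
\end{equation}

Put $W_0=W$, $L_0=L$ and $y_0=y$. Inductively, let $W_{k+1}$ be the blow-up of $W_k$ at $y_k$, let $L_{k+1}=\mm_{y_k}L_k\cdot\OO_{W_{k+1}}$, and let $y_{k+1}$ be the closed point of the strict transform of $\Delta$. The $y_k$ are regular real points, so every $L_k$ is admissible. Since $\Delta$ is regular, $s$ is a section of $L_k$ that vanishes on no exceptional curve of $W_k$. If $L_k$ is good, it is generated at $y_k$ by Lemma~\ref{lem:generated}, and hence
\[
H^1(W_{k+1},L_{k+1})=H^1(W_k,\mm_{y_k}L_k)=0.
\]
So all $L_k$ are good. A global section generating $L_k$ at $y_k$ is an element of $H^0(W,L)$ whose restriction to $\Delta$ has order exactly $k$. The image in \eqref{eq:onto} is therefore dense. It is also closed, being a submodule of a finite $A$-module. This proves \eqref{eq:onto}.

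It follows that $H^1(L(-\Delta))=0$. The bundle $L(-\Delta)$ is admissible and still has the section $s$. So it is good, and its total degree is smaller by one.
\end{proof}

\begin{proof}[Proof of \textup{(i)}$\Rightarrow$\textup{(iv)}]
Let $W$ be as in Lemma~\ref{lem:contract}. A high power of an ample admissible bundle is good. Good bundles have nonnegative degree on each exceptional curve, so Lemma~\ref{lem:descent} produces a good $L$ of degree zero on all of them. A section of $L$ that vanishes on no exceptional curve then has no zero at all. Hence $L\cong\OO_W$, and $H^1(W,\OO_W)=0$.

Since $H^2$ vanishes for coherent sheaves on $W$, we get $H^1(\Gamma,\OO_\Gamma)=0$ for each exceptional curve $\Gamma$. Being real, $\Gamma$ is geometrically integral and has real points. So $\Gamma\cong\PP^1_\R$. Every closed point of $W$ thus lies on a regular Cartier divisor, and $W$ is regular. It is the required resolution.
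\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec:A}
By Proposition~\ref{prop:sufficient}, only necessity remains. Assume that $X$ has the Fej\'er--Riesz property.

By \cite{Sch00}, a nonnegative polynomial that is not a sum of squares exists if $\dim X\ge3$, and also if $X$ is a nonsingular nonrational curve whose points at infinity are all real. A rational curve with a real point at infinity is an open subset of the line. Hence, if $X$ is a curve, it has a nonreal point at infinity, and $X_0$ is obtained by adding the real points at infinity. From now on $X$ is a surface. Put $A=\R[X]$ and $B=B(X)$.

\subsection{A partial compactification}
Let $V$ be a nonsingular projective surface containing a resolution of $X$ as an open subset. After further blow-ups, we may assume that the finitely many prime divisors of $V$ that are not prime divisors of $X$ are regular curves. Let $N$ be the union of the nonreal ones among them, and put
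\[
Y=V\setminus N.
\]
Every prime divisor of $X$ is one of $Y$, and the remaining prime divisors of $Y$ are real. Since $N$ has no real points, $Y(\R)=V(\R)$ is compact. Regular functions on $Y$ therefore lie in $B$. Conversely, a bounded function has no pole along a real curve. Thus
\begin{equation}\label{eq:bounded}
\OO(Y)=B .
\end{equation}

\begin{lemma}\label{lem:summand}
Every self-dual lattice $\Lambda$ on $Y$ is a direct summand of a trivial bundle on $Y_\C$. In particular, $P=H^0(Y_\C,\Lambda)$ is a finitely generated projective $B[i]$-module, and it generates $\Lambda$.
\end{lemma}

\begin{proof}
Let $M=\bigcap\Lambda_v$, where $v$ runs over the prime divisors of $X$. This is a finite $A[i]$-module with localizations $\Lambda_v$. Let $\mathfrak a\subseteq A$ be the ideal of the finite singular locus, and let the columns of $C\in K(i)^{r\times n}$ generate $\mathfrak aM$. These columns still generate each of those $\Lambda_v$.

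The matrix $F=C^*C$ has entries in $A[i]$. It vanishes at the singular points, and by continuity it is positive semidefinite at the nonsingular real points. So $F=G^*G$ with $G\in A[i]^{m\times n}$. Since the standard form is anisotropic, $G$ and $C$ have the same kernel over $K(i)$. As $C$ has rank $r$, we obtain $G=\iota C$ with $\iota\in K(i)^{m\times r}$ and $\iota^*\iota=I$.

For prime divisors $v$ of $X$ this gives $\iota\Lambda_v\subseteq R_v^m$. For the other prime divisors of $Y$ the same inclusion follows from \eqref{eq:real-valuation}. Dualizing, $\iota^*R_v^m\subseteq\Lambda_v$ for all $v$. Thus $\iota$ and $\iota^*$ are morphisms of sheaves $\Lambda\to\OO^m\to\Lambda$ on $Y_\C$ whose composition is the identity. The last assertion follows from \eqref{eq:bounded}.
\end{proof}

\subsection{Existence of bounded polynomials}

\begin{lemma}\label{lem:big}
Some divisor supported on $N_\C$ has positive self-intersection.
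\end{lemma}

\begin{proof}
Suppose that the intersection form on the components of $N_\C$ is negative semidefinite; this includes the case $N=\varnothing$. Then, for a divisor $D$ supported on $N_\C$,
\begin{equation}\label{eq:kernel}
D^2\ge0\quad\Longrightarrow\quad D\cdot Z=0\ \text{ for every component $Z$ of }N_\C .
\end{equation}

\emph{Case 1: $B\ne\R$.}
Let $b\in B$ be nonconstant, with divisor of zeros $D_0$ and divisor of poles $D_\infty$. The latter is supported on $N$, and $D_\infty^2=D_0\cdot D_\infty\ge0$. By \eqref{eq:kernel}, $D_0$ and $D_\infty$ are disjoint, and the resulting morphism $b\colon V\to\PP^1$ is constant on each component of $N_\C$. Let $Z$ be a component of the fibre over a general nonreal number. Then $Z$ is a smooth complete curve in $Y_\C$ with $Z\cap\overline Z=\varnothing$. The lattice of Lemma~\ref{lem:test}(ii) is not globally generated on $Y_\C$, contrary to Lemma~\ref{lem:summand}.

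\smallskip

\emph{Case 2: $B=\R$.}
Apply Lemma~\ref{lem:test}(i) to the components of $N_\C$, obtaining a lattice $\Lambda$ on $V$. By Lemma~\ref{lem:summand}, its restriction to $Y_\C$ is the image of a constant idempotent matrix. So it has a section $\xi$ without zeros on $Y_\C$. Let $E$ be the divisor of $\xi$, regarded as a rational section of $\Lambda$ on $V_\C$. Then $E$ is supported on $N_\C$, and $\xi$ is a section of $\Lambda(-E)$ with finitely many zeros.

For each component $Z$ of $N_\C$, the bundle $\Lambda(-E)|_Z\cong\OO_Z(-E)^2$ has the nonzero section $\xi|_Z$. Hence $E\cdot Z\le0$, and by conjugation also $\overline E\cdot Z\le0$. The function $\xi^*\xi$ is a nonzero constant, and the pairing on $\Lambda$ is regular on $V_\C$. So $D=-(E+\overline E)$ is effective. It satisfies $D\cdot Z\ge0$ for every $Z$, and therefore $D^2\ge0$. Now \eqref{eq:kernel} forces $E\cdot Z=0$ for every $Z$.

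It follows that $E^2=0$ and that $\xi|_Z$ has no zeros. Thus $\Lambda(-E)$ has a section without zeros on $V_\C$, and
\[
0=c_2(\Lambda(-E))=c_2(\Lambda)-c_1(\Lambda)\cdot E+E^2=c_2(\Lambda)>0,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:X0}
The scheme $X_0=\Spec B$ is a normal affine real surface with compact real locus. The morphisms $X\to X_0$ and $Y\to X_0$ are birational, and every prime divisor of $X_0$ is a prime divisor of $Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:big}, the intersection matrix of some connected component $N_0$ of $N_\C$ has a positive eigenvalue. By the Hodge index theorem $N_0$ is unique, hence defined over $\R$. By the Perron--Frobenius theorem, the largest eigenvalue has an eigenvector with positive entries. Approximate it by a rational vector, clear denominators and add the conjugate. We obtain an effective divisor $D$ on $V$ with support $N_0$ that has positive degree on every component of $N_0$.

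Thus $\OO(D)|_D$ is ample. By \cite[Theorem~III.4.2]{Hartshorne}, a multiple of $D$ is then the pull-back of an effective ample divisor under a birational morphism onto a normal projective surface. Removing this divisor gives a proper birational morphism from $V\setminus N_0$ onto a normal affine surface $X_0'$. The complete curves in $N\setminus N_0$ are contracted by it. So every prime divisor of $X_0'$ is one of $Y$, and normality gives $\R[X_0']=\OO(Y)=B$. Finally, $X_0'(\R)$ is the union of a finite set and the image of the compact set $V(\R)$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Lemma~\ref{lem:X0} gives the morphism $X\to X_0=\Spec B$ and condition (a).

\smallskip

\emph{No nonreal curve is contracted.}
Suppose that $v$ is a nonreal prime divisor of $X$ but not of $X_0$. By Lemma~\ref{lem:extend}, there is a self-dual lattice $\Lambda$ on $Y$ that is nonstandard exactly at $v$. The projective module $P$ of Lemma~\ref{lem:summand} agrees with $B[i]^r$ in codimension one, so $P=B[i]^r$. Since $P$ generates $\Lambda$, the stalk $\Lambda_v$ is standard. This contradiction proves (c).

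\smallskip

\emph{Nonreal points of $X_0$ are nonsingular.}
Suppose that $p\ne\overline p$ is a singular point of $X_{0,\C}$. Let $M$ be a second syzygy of the residue field of $p$ over $B[i]$. It is reflexive and locally free away from $p$. It is not free at $p$, since the residue field of a singular point has infinite projective dimension. Choose elements of $M$ that form a basis at $\overline p$, and use them to identify $M\otimes K(i)$ with $K(i)^r$.

Consider the finitely many curves $Z$ through $p$ at which $M$ is nonstandard. None contains $\overline p$, so none of the conjugate curves $\overline Z$ contains $p$. We can therefore define a self-dual lattice on $Y$ with the stalk of $M$ at each $Z$, the dual stalk at $\overline Z$, and standard stalks elsewhere. The associated projective module $P$ agrees with $M$ at every curve through $p$. Both modules are reflexive, so $M_p=P_p$ is free, a contradiction.

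\smallskip

\emph{Real points of $X_0$ are split rational.}
If $f\in B$ is nonnegative on $X_0(\R)$, it is nonnegative on $X(\R)$, so $f=\sum a_j^2$ with $a_j\in A$. The $a_j$ are bounded and hence lie in $B$. Lemma~\ref{lem:transfer} and Theorem~\ref{thmB} now show that every real point of $X_0$ is split rational. This proves (b).
\end{proof}

\section{Proof of Theorem~\ref{thmC}}\label{sec:C}
Put $A=\R[X]$.

\begin{proof}[Proof of sufficiency]
Let $f\ne0$ be nonnegative on $X(\R)$. By Theorem~\ref{thm:known}(ii), it suffices to show that $f$ is a sum of squares in the local ring at every closed point.

Let $c$ be the sum of the squares of a set of generators of the ideal of the nonreal singular points. Then $c>0$ on $X(\R)$. The surface $\Spec A[1/c]$ has compact real locus and only split rational singularities. By Theorem~\ref{thmA}, $f$ is a sum of squares in $A[1/c]$, hence at every real point.

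Let $q$ be a nonreal point, so that $A_q$ is factorial. Since $f$ has even order along real curves, we can write $f=g^2f'$ in $A_q$, where $f'$ lies in no real prime of height one. Then $f'$ is positive in every ordering of $K$. It is also positive in every ordering of the residue field of a prime of height one, since such an ordering is a specialization of an ordering of $K$. The residue field of $q$ has no ordering. By Theorem~\ref{thm:known}(iii), $f'$ is a sum of squares in $A_q$, and so is $f$.
\end{proof}

\begin{proof}[Proof of necessity]
The real points are split rational by Lemma~\ref{lem:transfer} and Theorem~\ref{thmB}. Let $q$ be a nonreal point.

We first show that every real curve through $q$, with prime ideal $\pp$, is principal at $q$. Let $s_1,\dots,s_k$ generate the symbolic power $\pp^{(m)}$, and let $h\in\pp^{(2m)}$. The module $\pp^{(2m)}/(\pp^{(m)})^2$ is supported on the finite singular locus. So there is $c\in A$, not vanishing at $q$, such that $ch\in(\pp^{(m)})^2$ locally at every real point. By compactness,
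\[
ch+\lambda\sum_j s_j^2\ge0\quad\text{on }X(\R)
\]
for large $\lambda$. This element is a sum of squares, and by \eqref{eq:real-valuation} it lies in $(\pp^{(m)})^2$. Consequently $\pp^{(2m)}A_q=(\pp^{(m)})^2A_q$, and $\pp^{(m)}A_q=\pp^mA_q$ whenever $m$ is a power of two. By Lemma~\ref{lem:rees}, the blow-up of $\pp A_q$ has no exceptional curve. It is therefore an isomorphism, and $\pp A_q$ is principal.

Now let $Z$ be any irreducible curve through $q$. Choose a nonsingular real point $x\notin Z$. Let $g$ be a general element of a sufficiently large finite-dimensional space of polynomials vanishing on $Z\cup\{x\}$. By Bertini's theorem, $\dv g=Z+\Gamma$, where $\Gamma$ is an integral curve that passes through $x$ and is nonsingular there. So $\Gamma$ is real, hence principal at $q$, and then so is $Z$. Thus $A_q$ is factorial.
\end{proof}

\section{Further consequences}\label{sec:further}

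\subsection{Proof of Corollary~\ref{cor:gaps}}
The ring $\R[X_S]$ is free over $\R[x,y]$ with basis $z^\alpha$, $\alpha\in\{0,1\}^s$. It is a domain, because the $g_j$ are independent modulo squares. The surface $X_S$ is a complete intersection and is nonsingular except over the finitely many singular points of the curve $g_1\cdots g_s=0$. Hence it is normal.

The group $\Sigma=\{\pm1\}^s$ acts on $X_S$ by changing the signs of the $z_j$. Consider an irreducible factor of $g_j$. Its infinitely many zeros in $K_S$ lift to real points of $X_S$, so some curve over it is real. Since $\Sigma$ permutes the curves over it transitively, all are real. Thus every component of $\{z_j=0\}$ is real. In particular, $X_S$ has nonsingular real points and is a real variety.

By Theorem~\ref{thmA}, it remains to show that (i) is equivalent to the Fej\'er--Riesz property of $X_S$. Suppose that $X_S$ has this property and that $F\succeq0$ on $K_S$. Then $F=G^*G$ with $G=\sum z^\alpha G_\alpha$, and averaging over $\Sigma$ gives the representation in (i).

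Conversely, assume (i), and let $F$ be a hermitian matrix over $\R[X_S][i]$ that is positive semidefinite on $X_S(\R)$. With the row $\omega=(z^\alpha)_\alpha$, put
\[
\widehat F=\sum_{\sigma\in\Sigma}\sigma(\omega^{\mathsf T}\omega\otimes F).
\]
This matrix has entries in $\C[x,y]$ and is positive semidefinite on $K_S$. By (i) and $g_j=z_j^2$, we have $\widehat F=G^*G$ over $\R[X_S][i]$. For the column $e=2^{-s}(z^{-\alpha})_\alpha$, the product $\sigma(\omega)e$ equals $1$ if $\sigma$ is the identity and $0$ otherwise. Hence
\[
F=(e\otimes I)^*\,\widehat F\,(e\otimes I)=G'^*G',
\qquad G'=G(e\otimes I).
\]
The matrix $G'$ can have poles only along components of the curves $\{z_j=0\}$. These are real, so by \eqref{eq:real-valuation} it has none. If $K_S$ is compact, then $B(X_S)=\R[X_S]$, which gives the last assertion.
\qed

\subsection{Examples}\label{ssec:examples}
Each of the following is a boundary description.

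\smallskip

\emph{The two sides of a cusp.}
Let $S_\pm=\{1-x^2-y^2,\ \pm(y^2-x^3)\}$. The two complex curves meet transversally, so $X_{S_\pm}$ is singular only at the two real points over the origin. For $S_+$ the singularities are $(y-z_2)(y+z_2)=x^3$, which are split rational, so certificates always exist. For $S_-$ they are $y^2+z_2^2=x^3$. The two complex exceptional curves are then conjugate, and certificates can fail to exist.

\smallskip

\emph{An unbounded set.}
Let $S=\{x,\,1-x,\,y,\,1-xy\}$, whose scalar preordering is known to be saturated \cite{Sch06}. The functions $(z_1,z_2,z_1z_3,z_4)$ define a birational morphism from $X_S$ to the product of two circles. It contracts only the four real lines $z_1=0$, $z_2=\pm1$, $z_4=\pm1$. So matrix certificates always exist.

\smallskip

\emph{The strip.}
For $S=\{x(1-x)\}$, the surface $X_S$ is the product of a circle and a line. Its bounded polynomials are those of the circle, so $X_S\to\Spec B(X_S)$ is not birational. Matrix certificates can therefore fail to exist, although scalar ones always do \cite{Marshall}. The failure on the cylinder $X_S$ itself can also be read off from an example in \cite[Section~2]{DKMV} by a Cayley transform.

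\subsection{Proof of Corollary~\ref{cor:analytic}}
The completion $A$ of $\OO$ is normal. Suppose that nonnegative germs are sums of squares. The proof of Lemma~\ref{lem:transfer}, with the analytic curve selection lemma and without the compactness step, shows that psd elements of $A$ are sums of squares. By Theorem~\ref{thmB}, $A$ is split rational.

Conversely, let $A$ be split rational. A nonnegative germ is psd in $\OO$, by the Artin--Lang property for analytic germs \cite{ABR}. It is therefore psd in $A$, and is a sum of two squares there by Theorem~\ref{thmB}. By Artin's approximation theorem \cite{Artin68}, it is a sum of two squares in $\OO$.
\qed

\end{document}
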